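# Geometrization of Eisenstein series and Arthur's conjectures on the residual spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that ABV-packets govern the residual automorphic spectrum of split adjoint groups of every type, at Iwahori level. For a large class of cuspidal data, we prove that each residual representation has a discrete Arthur parameter, that its local components lie in the ABV-packets of this parameter, and that its multiplicity is at most the one in Arthur's formula, sign character included. Over function fields the class contains all such data on Levi subgroups of type A. Over number fields it contains the unramified data on a maximal torus. We also prove existence theorems for residual representations. The proofs realize Eisenstein series as push-forwards in the vanishing cohomology of a single function, and shift no contours.

## 1. Introduction

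Arthur's packets were introduced as the local ingredients in a conjectural description of the discrete automorphic spectrum [Art89]. Over non-archimedean fields Vogan proposed a geometric candidate for them, now called ABV-packets [Vog93], [CFMMX22]. Cunningham, Hazeltine, Liu, Lo, Ray and Xu recently proved, assuming a twisted Kazhdan–Lusztig hypothesis, that for classical groups these are the packets of [Art13]. They propose ABV-packets as the definition of Arthur packets for every reductive group [CHLLRX26].

For most exceptional groups there is no other construction to compare with, so this proposal has to be tested against automorphic forms. Do the local components of square-integrable automorphic forms lie in ABV-packets? Do vanishing cycles control their multiplicities? In this paper we answer both questions for a large part of the residual spectrum, by an argument that is the same in all types.

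### 1.1. Arthur's conjectures on the residual spectrum

Let $G$ be a split adjoint semisimple group over a global field $k$, and let $M$ be a Levi subgroup. Let $\sigma$ be a unitary cuspidal representation of $M(\mathbb A)$ with Iwahori-fixed vectors at every finite place. We consider three cases.

- **(a)** $k$ is a number field, $M$ is a maximal torus, and $\sigma$ is unramified at all places. In this case we consider only representations of $G(\mathbb A)$ that are spherical at infinity.
- **(b)** $k$ is a function field and all simple factors of $M$ are of type A. This includes the maximal torus.
- **(c)** $k$ is a function field, $M$ is arbitrary, and $\sigma$ is generic, tempered at all places and square-integrable at one place.

In each case $\sigma$ has a parameter $\varphi:W_k\to\widehat M$ (Lemma 3.1). Put $J=Z_{\widehat G}(\varphi)$. A homomorphism $\mathrm{SL}_2\to J$, with neutral element $h$, extends $\varphi$ to an Arthur parameter $\psi$. It is *discrete* if its centralizer $A_\psi$ is finite.

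At a finite place $v$, vanishing cycles attach to an irreducible representation $\pi_v$ a representation $\tau_\psi(\pi_v)$ of $A_\psi$. It is nonzero exactly when $\pi_v\in\Pi^{\rm ABV}_{\psi_v}$ (Section 8.1). With Arthur's sign character $\varepsilon_\psi$, the multiplicity predicted by [Art89, Conjecture 8.1] is
$$m_\psi(\pi)=\dim\Big(\varepsilon_\psi\otimes\bigotimes_v\tau_\psi(\pi_v)\Big)^{A_\psi}.$$

For $\nu\in X^*(M)\otimes\mathbb R$, let $L^2(\sigma,\nu)$ be the part of the discrete spectrum with cuspidal support $(M,\sigma_{-\nu})$.

**Theorem 1.1** (Arthur's conjectures on the residual spectrum, Section 8). *Suppose that we are in case (a), (b) or (c), and that an irreducible representation $\pi$ occurs in $L^2(\sigma,\nu)$.*

1. *There is a discrete Arthur parameter $\psi$ extending $\varphi$ with $\nu=h/2$.*
2. *For every finite place $v$, we have $\pi_v\in\Pi^{\rm ABV}_{\psi_v}$.*
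3. *The multiplicity of $\pi$ in $L^2(\sigma,\nu)$ is at most $m_\psi(\pi)$.*

In cases (b) and (c), both copies of $\mathrm{SL}_2$ can act nontrivially in $\psi_v$. So the theorem reaches packets that are neither tempered nor Aubert dual to tempered packets. One cannot expect equality in (3) in general, since cusp forms should supply the rest of Arthur's multiplicity. We prove nothing about the cuspidal spectrum, or about ramification deeper than Iwahori level.

### 1.2. Existence of residual representations

**Theorem 1.2** (Section 9). *Let $\psi$ be a discrete Arthur parameter extending $\varphi$, and put $\nu=h/2$.*

1. *In cases (a) and (b), suppose that $L(\frac12,r)\ne0$ for every irreducible representation $r$ of $W_k$ in the $1$-eigenspace of $h$ on $\widehat{\mathfrak g}$. Let $\pi_v^0$ be the representation with Langlands parameter $\phi_{\psi_v}$ and trivial enhancement. Then $\bigotimes_v\pi_v^0$ occurs in $L^2(\sigma,\nu)$ with multiplicity one.*
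2. *Suppose that $M$ is a maximal torus and $\sigma$ is trivial. If $\pi$ has Iwahori-fixed vectors at all finite places and is spherical outside two of them, its multiplicity in $L^2(\sigma,\nu)$ equals $m_\psi(\pi)$. Consequently, the local components of $L^2(\sigma,\nu)$ at a finite place $v$ are exactly the Iwahori-spherical members of $\Pi^{\rm ABV}_{\psi_v}$.*

### 1.3. Geometrization of Eisenstein series

Both theorems come from a geometric model for Eisenstein series near the point $\sigma_\nu$. We form a vector space
$$X=Y\times E\times\prod_v\Sigma_v$$
and a function $Q$ on it. The factor $Y$ records the poles of the global $L$-functions, and $E$ records their zeros. Each $\Sigma_v$ is a transverse slice in a local Vogan variety.

Eisenstein series become push-forwards to the vanishing cohomology of $Q$ (Theorem 6.2). Square-integrable forms are then detected over the open orbit in $Y$ (Theorem 7.1). There the Thom–Sebastiani theorem produces the tensor product in Arthur's formula, with $\varepsilon_\psi$ coming from $E$.

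### Relation to other work

The residual spectrum was determined for $\mathrm{GL}_n$ by Mœglin and Waldspurger [MW89]. For classical groups it was studied in depth by Mœglin [Mœ91], [Mœ08]. For $G_2$ see [Lan76], [Kim96] and [Žam97]. Local packets for $G_2$ are constructed in [Tak26], and many ABV-packets for exceptional groups are computed in [CO26].

For general groups, the earlier results known to us concern everywhere unramified forms. They are due to Miller [Mil13], to De Martino, Heiermann and Opdam [DHO22], and to Kazhdan and Okounkov [KO22]. Hegde has also proved the square-integrability of these forms by equivariant localization. The closest work is [KO22], from which we take the idea that Eisenstein series are equivariant integrals over Springer resolutions. Only the spherical member of each packet is visible at that level.

Several other ideas are borrowed. The description of Eisenstein series by symmetrization is used in [KSV17]. The push-forward to vanishing cohomology is modelled on [KS11]. The argument of Section 7 adapts the method of Atiyah–Bott and Kirwan [Kir84] to the parabolic subgroups of [Lus95b], and it is a geometric counterpart of Franke's filtration [Fra98].

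## 2. Overview of the paper

Part I identifies residual forms with linear functionals on a module $\Theta$. Part II realizes $\Theta$ in vanishing cohomology and analyses it one orbit at a time. Part III deduces Theorems 1.1 and 1.2.

Sheaves have complex coefficients, and we ignore shifts of degree. Equivariant cohomology is completed with respect to its grading. We write $i^!$ for restriction with supports to the closed subset indicated, $\omega$ for a dualizing complex, and $\phi_Q$ for vanishing cycles. For a representation $V$ of a torus, $\mathrm{eu}(V)$ is the product of its weights.

# Part I. Eisenstein series

## 3. Cuspidal data and their $L$-functions

In this section we construct the spaces $Y$ and $E$.

Put $D=Z(\widehat M)^\circ$. Its Lie algebra $\mathfrak d=X^*(M)\otimes\mathbb C$ parametrizes the twists $\sigma_\lambda$. Let $\mathcal P(M)$ be the set of parabolic subgroups with Levi factor $M$. For $P\in\mathcal P(M)$, let $\widehat{\mathfrak n}_P$ be the dual nilradical and $\widehat{\mathfrak n}_P^-$ its opposite.

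### 3.1. Parameters

In cases (a) and (b), $\sigma$ is generic and has multiplicity one. In case (c), $\sigma$ denotes the generic copy of the representation. This is the orthogonal complement, in its isotypic space of cusp forms, of the forms with zero Whittaker function. Over function fields we fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

**Lemma 3.1.** *There is a semisimple $\varphi:W_k\to\widehat M$, pure of weight zero, such that $Z_{\widehat M}(\varphi)^\circ=D$ and each $\sigma_v$ is the generic representation with the tempered parameter $\varphi_v$. If an element of $N_G(M)/M$ fixes the class of $\varphi$, then it fixes $\sigma$. The converse holds in cases (a) and (b).*

*Proof.* Case (a) is class field theory.

In case (b), the derived group of $\widehat M$ is a product of special linear groups. Hence $M$ is the quotient of a product of general linear groups by a split central torus. The assertions follow from [Laf02], Schur's lemma and strong multiplicity one.

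In case (c), take a parameter $\varphi$ given by [Laf18]. It is pure because the Satake parameters are tempered. By [GL17], $\varphi_v$ has the same infinitesimal parameter as $\sigma_v$. By [Del80, 1.8.4] it is tempered, so it is the parameter of $\sigma_v$. It is discrete at one place, which gives $Z_{\widehat M}(\varphi)^\circ=D$. Finally, a generic representation with Iwahori-fixed vectors is determined by its infinitesimal parameter, and the generic copy of $\sigma$ is canonical. $\square$

Thus $J$ is reductive, with maximal torus $D$. At a finite place, $\varphi_v$ is given by an $\mathfrak{sl}_2$-triple $(x_v,h_v,f_v)$ and a compact element $s_v$ commuting with it. Since $J$ is reductive, we can choose these data to be centralized by $J$.

Fix $\nu\in\mathfrak d_{\mathbb R}$. A subscript $a\in\mathbb R$ denotes the $a$-eigenspace of $\nu$. Put
$$H=Z_J(\nu),\qquad Y=\mathfrak j_{-1}.$$
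The group $H^\circ$ has finitely many orbits on $Y$. Let $W_H$ be its Weyl group, and let $\Delta$ be the product of its positive roots.

### 3.2. The space of zeros

Decompose $\widehat{\mathfrak g}=\bigoplus_r\widehat{\mathfrak g}^{\,r}\otimes r$ under $J\times W_k$, with $r$ irreducible. The completed $L$-functions $L(s,r)$ have the following properties on the real line.

- They have poles only for trivial $r$. These are simple and lie at $s=0,1$.
- Their zeros lie in $0<s<1$, and $\operatorname{ord}_sL(\cdot,r)=\operatorname{ord}_{1-s}L(\cdot,r^\vee)$.
- If $r$ is orthogonal, the order at $\frac12$ is even.

Over function fields these follow from [Del80] and Poincaré duality. Over number fields they are classical properties of Hecke $L$-functions.

For $0<s<1$, choose a vector space $Z(r,s)$ of dimension $\operatorname{ord}_sL(\cdot,r)$. By the last two properties, we can pair $Z(r,s)$ perfectly with $Z(r^\vee,1-s)$ in such a way that $\bigoplus\widehat{\mathfrak g}^{\,r}\otimes Z(r,s)$ is a symplectic representation of $J$. Define the $H$-stable subspace
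$$E=\bigoplus_r\ \bigoplus_{0<s<1}\widehat{\mathfrak g}^{\,r}_s\otimes Z(r,s).$$
Each $y\in Y$ gives a quadratic form $\xi\mapsto(y\xi,\xi)$ on $E$. Its radical is $\{\xi:y\xi=0\}$.

## 4. Residual forms as linear functionals

In this section we translate the problem into a question about lattices.

### 4.1. The module of Eisenstein series

Let $S$ be a finite set of finite places containing those where $\sigma$ is ramified. Let $K_S$ be the product of Iwahori subgroups at $S$ and of the standard maximal compact subgroups elsewhere. Let $\mathcal H=\bigotimes_{v\in S}\mathcal H_v$ be the product of the Iwahori–Hecke algebras.

Let $\mathcal O$ be the ring of formal power series in $\epsilon\in\mathfrak d$, and let $\mathbb K$ be its fraction field. For $P\in\mathcal P(M)$ put
$$I_P=\operatorname{Ind}_P^G(\sigma_{\nu+\epsilon})^{K_S}.$$
This is an $\mathcal H$-module, free of finite rank over $\mathcal O$.

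The global intertwining operators identify all the spaces $I_P\otimes\mathbb K$ with a single space $\mathcal I$, in which the $I_P$ are lattices. By the generic irreducibility of parabolic induction, $\mathcal I$ is an absolutely simple $\mathcal H\otimes\mathbb K$-module.

Let $W_\sigma\subset N_G(M)/M$ be the stabilizer of $\sigma_\nu$. It acts semilinearly on $\mathcal I$ through intertwining operators, commuting with $\mathcal H$. By Lemma 3.1 it contains $N_H(D)/Z_H(D)$, with equality in cases (a) and (b). Put $\operatorname{Tr}=\sum_{w\in W_\sigma}w$.

Let $\mathfrak c_P\subset\mathfrak d_{\mathbb R}$ be the chamber on which the weights of $\widehat{\mathfrak n}_P^-$ are positive. Using the Killing form, call $P$ *bad* if $\langle\eta,\nu\rangle\ge0$ for some nonzero $\eta\in\overline{\mathfrak c}_P$. Define
$$\Theta=\sum_P\operatorname{Tr}(I_P),\qquad\Theta_{\rm bad}=\sum_{P\text{ bad}}\operatorname{Tr}(I_P).$$

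**Proposition 4.1.** *The complex conjugate of $L^2(\sigma,\nu)^{K_S}$ is the continuous dual of $\Theta/\Theta_{\rm bad}$. If this quotient has finite dimension, it is isomorphic to $L^2(\sigma,\nu)^{K_S}$ as an $\mathcal H$-module.*

*Proof.* Let $F$ be a $K_S$-invariant automorphic form with cuspidal support $(M,\sigma^\vee_{-\nu})$. The component of type $\sigma^\vee_{-\nu}$ of its constant term along $P$ is a continuous functional $\ell_{F,P}$ on $I_P$. These functionals determine $F$. By Langlands' criterion, $F$ is square-integrable if and only if $\ell_{F,P}=0$ for all bad $P$ [MW95, I.3.7, I.4.11].

Consider a form
$$F=\partial\big(b(\epsilon)\operatorname{Eis}(f',-\nu-\epsilon)\big)\big|_{\epsilon=0}.\tag{4.1}$$
Here $f'\in\operatorname{Ind}_{P_0}^G\sigma^\vee$, the operator $\partial$ is a differential operator with constant coefficients, and the polynomial $b$ clears the poles of the Eisenstein series and intertwining operators. The formula for constant terms and the adjunction formula for intertwining operators [MW95, II.1.7–8] give
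$$\ell_{F,P}(f)=\partial\big(b\,\langle\operatorname{Tr}f,f'\rangle\big)\big|_{\epsilon=0}.\tag{4.2}$$

Every square-integrable $F$ is a finite sum of forms (4.1), by [MW95, VI.2.1]. So its functionals come from a single continuous functional on $\Theta$.

Conversely, we have $\Theta\subset b^{-1}I_{P_0}$. By the Artin–Rees lemma, a continuous functional on $\Theta$ extends continuously to $b^{-1}I_{P_0}$. It is then a finite sum of functionals (4.2), so it comes from an automorphic form.

The last assertion holds because the conjugate of a unitary representation is its contragredient. $\square$

### 4.2. Whittaker normalization

Let $e_v\in\mathcal H_v$ be the idempotent of the sign character of the finite Hecke algebra, and put $e=\bigotimes_ve_v$. Write $L^S(1,\widehat{\mathfrak n}_P)\in\mathbb K$ for the $L$-function of $\sigma_{\nu+\epsilon}$ and $\widehat{\mathfrak n}_P$ at $s=1$, with the factors at $S$ removed.

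**Lemma 4.2.** *There is a $W_\sigma$-equivariant isomorphism $\operatorname{Wh}:e\mathcal I\to\mathbb K$ such that, for all $P$,*
$$\operatorname{Wh}(eI_P)=L^S(1,\widehat{\mathfrak n}_P)^{-1}\mathcal O.$$

*Proof.* Let $\operatorname{Wh}(f)$ be the Whittaker function of $\operatorname{Eis}(f)$, evaluated at a point $a$ of the adelic maximal torus. It is equivariant by the functional equations, and it is an Euler product of Jacquet integrals [Sha10]. As $G$ is adjoint, the choice of $a$ lets us prescribe the conductor of the generic character at every finite place.

At finite $v\notin S$, take the character to be unramified. The local factor is then a unit times $L_v(1,\widehat{\mathfrak n}_P)^{-1}$, by [CS80].

At $v\in S$, take the conductor for which the image of $e_v$ maps isomorphically onto the twisted Jacquet module [ChS18]. The Jacquet functional is holomorphic and nonzero for every twist. So the image of $e_v$ is free of rank one, and a generator is sent to a unit.

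At an archimedean place, the spherical Jacquet integral is $L_v(1,\widehat{\mathfrak n}_P)^{-1}$ times an entire Weyl-invariant function of the parameter. For each value of the parameter, this function is not identically zero in $a_v$. Choose $a_v$ so that it is nonzero at $\epsilon=0$. $\square$

The lemma remains true if $e$ is replaced by a conjugate idempotent.

# Part II. The geometrization of Eisenstein series

## 5. Vogan varieties and induced representations

In this section we realize the local factors of $I_P$ on Vogan varieties. Fix $v\in S$.

### 5.1. The Hecke algebra

Put $t_v=s_vq_v^{-h_v/2-\nu}$, and define
$$V_v=\{z\in\widehat{\mathfrak g}:\operatorname{Ad}(t_v)z=q_v^{-1}z\},\qquad H_v=Z_{\widehat G}(t_v).$$
Consider the variety of pairs $(z,B)$, where $B$ is a Borel subgroup containing $t_v$ and $z\in V_v\cap\operatorname{Lie}B$. Let $\mathcal S_v$ be the direct image on $V_v$ of its constant sheaf.

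We use the following two facts from the Deligne–Langlands correspondence [KL87], [CG97], [Lus89], [Lus95a]. See [Sol25] for the completed form, and [AO26] for the normalization.

**(K1)** The completion $\widehat{\mathcal H}_v$ at the central character $t_v$ is isomorphic to $\operatorname{Ext}^*_{H_v}(\mathcal S_v,\mathcal S_v)$. Moreover,
$$\mathcal S_v=\bigoplus_\pi\pi^{\rm Iw}\otimes\mathcal{IC}(\pi),$$
where $\pi$ runs over the Iwahori-spherical representations with this central character. The generic one corresponds to the constant sheaf.

**(K2)** Let $p$ be the projection from $V_v\cap(\widehat{\mathfrak m}+\widehat{\mathfrak n}_P^-)$ to $V_v\cap\widehat{\mathfrak m}$. Put $\operatorname{Res}=p_*i^!$, with left adjoint $\operatorname{Ind}$, and let $\mathcal S_v^M$ be the analogue of $\mathcal S_v$ for $M$. Then $\operatorname{Res}\mathcal S_v$ is a direct sum of shifts of summands of $\mathcal S^M_v$, and $\operatorname{Ind}\mathcal S_v^M$ is a summand of $\mathcal S_v$. If $e_P$ is the idempotent of this summand, the $\widehat{\mathcal H}_v^M$-module $e_P\pi^{\rm Iw}$ is the part with central character $t_v$ of the Jacquet module along the parabolic opposite to $P$.

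By (K1), we may replace $e_v$ by a conjugate idempotent that projects $\mathcal S_v$ onto a constant summand.

### 5.2. Transverse slices

Put $\Sigma_v=V_v\cap\ker\operatorname{ad}f_v$. Then $x_v+\Sigma_v$ is an $H$-stable transverse slice to the orbit of $x_v$. We restrict sheaves to $\Sigma_v$ along $z\mapsto x_v+z$.

On $\Sigma_v$ we have $h_v/2+\nu=1$ and $h_v\le0$. So the eigenvalues of $\nu$ there are at least $1$. Put $\Sigma_{v,P}=\Sigma_v\cap\widehat{\mathfrak n}_P^-$.

**Lemma 5.1.** *The module $\mathrm H^*_D(\Sigma_{v,P},i^!\mathcal S_v)$ is free over $\mathcal O$. Its invariants under $Z_{\widehat M}(\varphi_v)$ are isomorphic, as an $\mathcal H_v\otimes\mathcal O$-module, to $\operatorname{Ind}_P^G(\sigma_{v,\nu+\epsilon})^{\rm Iw}$.*

*Proof.* Let $\Psi$ be the functor taking the $D$-equivariant stalk at $x_v$. Hyperbolic localization commutes with smooth pull-back, hence with restriction to the slice. So the module in question is $\Psi(\operatorname{Res}\mathcal S_v)$. By (K2) and adjunction,
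$$\Psi(\operatorname{Res}\mathcal S_v)=\operatorname{Ext}^*(\mathcal S_v^M,\operatorname{Res}\mathcal S_v)\otimes_{\widehat{\mathcal H}_v^M}\Psi(\mathcal S_v^M)=\widehat{\mathcal H}_ve_P\otimes_{\widehat{\mathcal H}^M_v}\Psi(\mathcal S^M_v).$$
The functor $\widehat{\mathcal H}_ve_P\otimes-$ is left adjoint to $\pi\mapsto e_P\pi$. By Bernstein's second adjointness, it is induction from $P$.

Since $\varphi_v$ is tempered, $x_v$ lies in the open orbit of $V_v\cap\widehat{\mathfrak m}$. The torus $D$ acts trivially on this space. Therefore $\Psi(\mathcal S_v^M)$ is the sum of the modules $\rho\otimes\pi^M(\varphi_v,\rho)^{\rm Iw}$, twisted by $\nu+\epsilon$. The term with $\rho$ trivial is $\sigma_v$. $\square$

## 6. The global potential

In this section we assemble the local slices and the global $L$-functions.

### 6.1. Vanishing cohomology

Define
$$X'=E\times\prod_{v\in S}\Sigma_v,\qquad X=Y\times X',\qquad Q(y,\xi,z)=(y\xi,\xi)+\sum_v\langle y,z_v\rangle.$$
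The group $H$ acts linearly on $X$ and preserves $Q$. The eigenvalues of $\nu$ on $X'$ are positive, so $X^D=0$. Put
$$\mathcal F=\omega_{Y\times E}\boxtimes\mathop{\boxtimes}_v\mathcal S_v|_{\Sigma_v},\qquad\Phi=\phi_Q\mathcal F.$$
For an $H^\circ$-stable open subset $U\subset Y$, put
$$\mathbb V(U)=\mathrm H^*_{H^\circ}(U\times X',\Phi).$$
By (K1), $\mathcal H$ acts on all these objects.

**Lemma 6.1.** *If $(y,\xi,z)$ lies in the support of $\Phi$, then $y\xi=0$ and $[y,z_v]=0$ for all $v$.*

*Proof.* The point is a stratified critical point of $Q$. So $\xi$ lies in the radical of the quadratic form, and $y\xi=0$.

Fix $v$ and drop it from the notation. By transversality, the restriction of $y$ to the slice extends to a covector that is conormal to the orbit of $x+z$. Thus $[x+z,y+u]=0$ for some $u\in[f,\widehat{\mathfrak g}]$. Since $y$ commutes with $x$ and $f$, this gives
$$[x+z,u]=-[z,y]\in\ker\operatorname{ad}f.$$
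Suppose $u\neq0$, and let $u'$ be its component of highest $h_v$-weight. The highest component of $[x+z,u]$ is $[x,u']$, a nonzero element of $[x,\widehat{\mathfrak g}]$. But this space meets $\ker\operatorname{ad}f$ trivially. Hence $u=0$ and $[y,z]=0$. $\square$

We will use the fact that hyperbolic localization, for a torus preserving $Q$, commutes with $\phi_Q$ [Bra03], [Ric19].

### 6.2. Eisenstein classes

Let $X_P\subset X$ be the sum of the weight spaces that are positive on $\mathfrak c_P$. Define $Y_P$ and $E_P$ in the same way. Put
$$\mathbb I_P=\mathrm H_D^*(X_P,i^!\mathcal F)=\bigotimes_v\mathrm H_D^*(\Sigma_{v,P},i^!\mathcal S_v).$$
Since $Q$ vanishes on $X_P$, there is a push-forward $i_{P*}:\mathbb I_P\to\mathrm H^*_D(X,\Phi)$.

The subspace $X_P$ is stable under a Borel subgroup of $H^\circ$. Integration over the flag variety is given, up to sign, by the Demazure operator $\partial_H=\Delta^{-1}\sum_{w\in W_H}\operatorname{sgn}(w)w$. Define
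$$\theta_P=\partial_H\circ i_{P*}:\mathbb I_P\to\mathbb V(Y),\qquad\mathbf\Theta=\sum_P\theta_P(\mathbb I_P),\qquad\mathbf\Theta_{\rm bad}=\sum_{P\text{ bad}}\theta_P(\mathbb I_P).$$

**Theorem 6.2** (Geometrization of Eisenstein series). *There is an $\mathcal H$-linear map $\kappa:\mathbf\Theta\to\Theta$, invariant under $H/H^\circ$, which takes $\theta_P(\mathbb I_P)$ onto $\operatorname{Tr}(I_P)$ for every $P$.*

*Proof.* We first compute the $L$-function in Lemma 4.2 up to units. It is the product of the factors $L^S(1+\alpha(\nu+\epsilon),r)$, where $\alpha$ runs over the weights of $D$ in the $r$-part of $\widehat{\mathfrak n}_P$. There are four contributions.

- The poles at $1$ contribute $\Delta^{-1}$.
- The poles at $0$ contribute $\mathrm{eu}(Y\cap\widehat{\mathfrak n}_P)^{-1}=\mathrm{eu}(Y_P)/\mathrm{eu}(Y)$.
- The zeros contribute $\mathrm{eu}(E_P)$, by the functional equation.
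- Removing the factor at $v\in S$ contributes the Euler class of the $q_v$-eigenspace of $t_v$ on $\widehat{\mathfrak n}_P\cap\ker\operatorname{ad}x_v$. This space is dual to $\Sigma_{v,P}$.

Therefore
$$L^S(1,\widehat{\mathfrak n}_P)^{-1}\mathcal O=\frac{\Delta\,\mathrm{eu}(Y)}{\mathrm{eu}(X_P)}\,\mathcal O.\tag{6.1}$$

Hyperbolic localization gives $\mathbb I_P=\mathrm H_D^*(X_P,i^!\Phi)$. By the localization theorem, $i_{P*}$ and push-forward from the origin then give isomorphisms
$$\mathbb I_P\otimes\mathbb K\cong\mathrm H^*_D(X,\Phi)\otimes\mathbb K\cong\mathrm H^*_D(\{0\},i^!\mathcal F)\otimes\mathbb K.$$
The groups $Z_{\widehat M}(\varphi_v)$ act on the two outer terms, compatibly. Let $\mathcal I'$ be the summand of invariants, and let $I'_P\subset\mathcal I'$ be the corresponding summand of $i_{P*}\mathbb I_P$. The group $N_H(D)/Z_H(D)$ acts semilinearly on $\mathcal I'$, commuting with $\mathcal H$.

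On the summand $e\mathcal F=\omega_X$ we have the class $[0]$ of the origin, which is invariant under $N_H(D)$. Moreover,
$$eI'_P=\mathcal O\,[X_P]=\mathrm{eu}(X_P)^{-1}\mathcal O\,[0].$$

By Lemma 5.1, $I_P\cong I'_P$. Since $\mathcal I$ is absolutely simple, there is a unique isomorphism $\mathcal I\cong\mathcal I'$ that is given on $e\mathcal I$ by
$$f\longmapsto\frac{\operatorname{Wh}(f)}{\Delta^2\,\mathrm{eu}(Y)}\,[0].$$
The denominator is invariant under $N_H(D)$. By uniqueness, the isomorphism is therefore equivariant for this group.

It carries $I_P$ to a scalar multiple of $I'_P$. Applying $e$ and using Lemma 4.2 and (6.1), we find that
$$I_P=\Delta^{-1}I'_P.$$

Now define $\kappa$ by localizing, projecting to $\mathcal I'=\mathcal I$, and summing over $W_\sigma/W_H$. If $f'\in I_P'$ is the projection of $i_{P*}f$, then $\kappa\theta_P(f)=\operatorname{Tr}(f'/\Delta)$. The theorem follows. $\square$

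## 7. Restriction to the open orbit

In this section we compute $\mathbf\Theta/\mathbf\Theta_{\rm bad}$. Let $C_0\subset Y$ be the set of points whose stabilizer in $H^\circ$ is finite. We will see that $C_0$ is either empty or the open orbit.

**Theorem 7.1.** *The restriction map $\mathbb V(Y)\to\mathbb V(C_0)$ is surjective. Its kernel meets $\mathbf\Theta$ exactly in $\mathbf\Theta_{\rm bad}$.*

### 7.1. The parabolic subgroup attached to an orbit

Let $C$ be an $H^\circ$-orbit in $Y$. Choose $y\in C$, with stabilizer $Z$. Complete $y$ to an $\mathfrak{sl}_2$-triple $(y^+,h,y)$ with $y^+\in\mathfrak j_1$, $h\in\mathfrak h$ and $[h,y]=-2y$. The centralizer of the triple in $H^\circ$ is a Levi factor of $Z$. Let $D_y$ be a maximal torus in it, and let $W_y$ be the quotient by $D_y$ of its normalizer in this Levi factor.

After conjugation we have $D_y\subset D$ and $h\in\mathfrak d$. The element $\eta_0=\nu-h/2$ lies in $\mathfrak d_y$. By the representation theory of $\mathfrak{sl}_2$, its eigenvalues are:

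- negative on the normal space $Y/[\mathfrak h,y]$;
- positive on the Lie algebra of the unipotent radical of $Z$;
- positive on the vectors of $X'$ killed by $y$, since $h\le0$ and $\nu>0$ on these vectors.

If $D_y$ is trivial, then $\eta_0=0$. So $\nu=h/2$ and $C$ is open. This proves the assertion about $C_0$.

From now on suppose that $D_y\ne1$. Choose a rational $\eta\in\mathfrak d_y$ close to $\eta_0$, on which no root that is nontrivial on $D_y$ vanishes. The three statements above also hold for $\eta$.

Write $X_\ge$, $X'_\ge$ and $Y_\ge$ for the sums of the non-negative eigenspaces of $\eta$. Let $H_\ge\subset H^\circ$ be the corresponding parabolic subgroup. Its Levi factor is $H'=Z_{H^\circ}(D_y)$.

Call $P$ *adjacent* if $\eta\in\overline{\mathfrak c}_P$. Since $h$ is orthogonal to $\mathfrak d_y$, we have $\langle\eta,\nu\rangle=\langle\eta,\eta_0\rangle\ge0$. So adjacent parabolic subgroups are bad.

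The orbit $H_\ge y$ is open in $Y_\ge$, because the normal space has negative weights. Hence the proper map
$$\mu:H^\circ\times^{H_\ge}Y_\ge\to Y$$
has image $\overline C$. The group $Z_\ge=Z\cap H_\ge$ contains a Borel subgroup of $Z^\circ$. So the dense orbit $H^\circ/Z_\ge$ is proper over $C$, and therefore
$$\mu^{-1}(C)=H^\circ/Z_\ge.\tag{7.1}$$

Let $i_C$ be the inclusion of $C\times X'$, and put
$$\mathbb J=\mathrm H^*_{D_y}(\{y\}\times X',i_C^!\Phi).$$
This is a module over $R=\mathrm H^*_{D_y}(\mathrm{pt})$, and $\mathrm H^*_{H^\circ}(C\times X',i_C^!\Phi)=\mathbb J^{W_y}$.

For adjacent $P$ we have $X_P\subset X_\ge$. Push-forward followed by $\partial_{H'}$ maps $\mathbb I_P$ to $\mathrm H^*_{H_\ge}(X_\ge,i^!\Phi)$. Let $\mathbf\Theta'$ be the sum of these images.

By Lemma 6.1, the part of the support of $\Phi$ lying over $y$ is contained in $X'_\ge$. Restriction to the open orbit $H_\ge y$, and then to $y$, therefore gives a map $\mathbf\Theta'\to\mathbb J$. Let $\mathbb J_0$ be its image. It is an $R$-submodule, because $D_y$ is central in $H'$.

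### 7.2. Leading terms along an orbit

**Lemma 7.2.** *The $R$-module $\mathbb J$ is free, and $\mathbb J_0$ is a direct summand.*

*Proof.* Let $p:X_\ge\to X^{D_y}$ be the projection, and put $\mathcal G=p_*i^!\mathcal F$. Then $p_*i^!\Phi=\phi_Q\mathcal G$.

The fibre of $Y_\ge\to Y^{D_y}$ through $y$ is an orbit of the unipotent radical of $H_\ge$. Together with Lemma 6.1, this gives
$$\mathbb J=\mathrm H^*_{D_y}\big(\{y\}\times X'^{D_y},\phi_Q\mathcal G\big).$$
For adjacent $P$ we have $X_P=p^{-1}(X_P^{D_y})$, so $\mathbb I_P=\mathrm H^*_D(X_P^{D_y},i^!\mathcal G)$. The map $\mathbb I_P\to\mathbb J$ is obtained by applying a natural transformation to $\mathcal G$.

The complex $\mathcal F$ is pure, and hyperbolic localization preserves purity [Bra03]. So $\mathcal G$ is a direct sum of shifts of $H'$-equivariant perverse sheaves. The connected central subgroup $D_y$ acts trivially on $X^{D_y}$, so each of these sheaves is $H'/D_y$-equivariant.

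It follows that $\mathbb I_P\to\mathbb J$ is obtained from a map of vector spaces by completed tensor product with $R$. This proves both assertions. $\square$

Let $U\subset Y$ be an $H^\circ$-stable open subset in which $C$ is closed.

**Lemma 7.3.** *The push-forward $\mathbb J^{W_y}\to\mathbb V(U)$ is injective. If the image of $j$ is the restriction of an element of $\mathbf\Theta$, then $j\in\mathbb J_0$.*

*Proof.* Restrict further to $\mathbb J'=\mathrm H^*_{D_y}(\{y\}\times X',\Phi)$. The torus $D_y$ has no invariants in the normal space to $C$. By the localization theorem, $\mathbb J\to\mathbb J'$ is an isomorphism over the fraction field of $R$. Since $\mathbb J$ is free, the first assertion follows.

For the second, Lemma 7.2 shows that it is enough to prove the following: the image of each $\theta_P(f)$ in $\mathbb J'$ lies in $\mathbb J_0\otimes\operatorname{Frac}R$.

Let $\delta=\Delta/\Delta_{H'}$. It is invariant under $W_{H'}$ and is not identically zero on $\mathfrak d_y$. We have
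$$\delta\,\theta_P(f)=\sum_{w\in W_{H'}\backslash W_H}\pm\,\partial_{H'}\big(i_{wP*}(wf)\big).$$
For each $w$ there is an adjacent $P'$ with $X_{P'}^{D_y}=X_{wP}^{D_y}$. By the localization theorem, the images of $i_{wP*}$ and $i_{P'*}$ agree once we invert the weights that are nontrivial on $D_y$.

So there is a $W_{H'}$-invariant polynomial $b$, not identically zero on $\mathfrak d_y$, such that $b\,\theta_P(f)$ is the $H'$-equivariant push-forward of some $g\in\mathbf\Theta'$.

By (7.1), $Y_\ge\cap U=H_\ge y$. The image in $\mathbb J'$ of the push-forward of $g$ is thus the image of $g$ in $\mathbb J_0$, multiplied by the Euler class of the normal bundle of $H_\ge y$ in $C$. This proves the claim. $\square$

**Lemma 7.4.** *For each $j\in\mathbb J_0\cap\mathbb J^{W_y}$ there is an element of $\mathbf\Theta_{\rm bad}$ whose restriction to $U$ is the image of $j$.*

*Proof.* Let $\Delta_y$ be the product of the positive roots of $D_y$ in the Levi factor of $Z$. Choose $g\in\mathbf\Theta'$ with image $\Delta_yj$ in $\mathbb J_0$. Its push-forward along $H^\circ\times^{H_\ge}X_\ge\to X$ is a sum of classes $\theta_P(f)$ with $P$ adjacent. So it lies in $\mathbf\Theta_{\rm bad}$, and it is supported over $\overline C$.

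By (7.1), its restriction to $U$ is the image of the integral of $\Delta_yj$ over $Z/Z_\ge$. This variety is a finite union of flag varieties. Up to sign, the integral is a sum of $W_y$-translates of $\Delta_yj/\Delta_y$. It is therefore a nonzero multiple of $j$. $\square$

**Lemma 7.5.** *If $P$ is bad, then $Y_P$ does not meet $C_0$.*

*Proof.* Suppose that $y\in Y_P\cap C_0$, so that $\nu=h/2$. Let $\eta\in\overline{\mathfrak c}_P$ be nonzero. We must show that $\langle\eta,\nu\rangle<0$.

For $a>0$, the map $(\operatorname{ad}y)^{2a}:\widehat{\mathfrak g}_a\to\widehat{\mathfrak g}_{-a}$ is bijective and does not lower the eigenvalues of $\eta$. Hence
$$\langle\eta,\nu\rangle=\sum_{a>0}a\big(\operatorname{tr}(\eta\,|\,\widehat{\mathfrak g}_a)-\operatorname{tr}(\eta\,|\,\widehat{\mathfrak g}_{-a})\big)\le0.$$
Suppose that equality holds. Then the maps remain bijective when $y$ is replaced by its $\eta$-invariant component $y_0$. In particular $[\mathfrak h,y_0]=Y$, so $y_0\in C_0$. This is impossible, because $\eta$ fixes $y_0$. $\square$

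*Proof of Theorem 7.1.* Start from $C_0$ and add one orbit $C$ at a time, keeping the union $U$ open. By Lemma 7.3, the long exact sequence at each stage breaks into short exact sequences
$$0\to\mathbb J^{W_y}\to\mathbb V(U)\to\mathbb V(U\smallsetminus C)\to0.$$
This proves surjectivity.

The module $\mathbf\Theta_{\rm bad}$ restricts to zero on $C_0$, by Lemma 7.5. Conversely, suppose that $\theta\in\mathbf\Theta$ vanishes on $U\smallsetminus C$. By Lemma 7.3, its restriction to $U$ comes from $\mathbb J_0\cap\mathbb J^{W_y}$. By Lemma 7.4, we can subtract an element of $\mathbf\Theta_{\rm bad}$ so that $\theta$ vanishes on $U$. After finitely many stages $U=Y$, and we conclude that $\theta\in\mathbf\Theta_{\rm bad}$. $\square$

# Part III. Application to Arthur packets

## 8. Proof of Arthur's conjectures on the residual spectrum

In this section we prove Theorem 1.1.

### 8.1. The local packets

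Let $\psi$ be an Arthur parameter extending $\varphi$, with $\nu=h/2$ and lowering operator $y$. The infinitesimal parameter of $\psi_v$ is $t_v$. The pair $(x_v,y)$ is the regular covector on $V_v$ attached to $\psi_v$ [CFMMX22]. We define
$$\tau_\psi(\pi_v)=\phi_y\big(\mathcal{IC}(\pi_v)|_{\Sigma_v}\big)_0,$$
with its natural action of $A_\psi$. We set it equal to zero if $\pi_v$ has another infinitesimal parameter.

This is the normal Morse group, which defines the packets and their pairings in [ABV92] and [Vog93]. It is concentrated in one degree. Its dimension is that of $\mathrm{NEvs}_{\psi_v}\mathcal{IC}(\pi_v)$, by the appendices to [CHLLRX26]. In particular, it is nonzero exactly on $\Pi^{\rm ABV}_{\psi_v}$. It is the trivial representation when $\varphi_v$ is unramified and $\pi_v$ is the spherical representation with Satake parameter $t_v$.

### 8.2. Proof of Theorem 1.1

Each $\pi_v$ is a subquotient of a representation induced from a twist of $\sigma_v$, so it has Iwahori-fixed vectors. Choose $S$ so that $\pi^{K_S}\ne0$. We argue in three steps.

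**Step 1: the parameter.** By Theorem 6.2, $\Theta/\Theta_{\rm bad}$ is a quotient of the $H/H^\circ$-invariants in $\mathbf\Theta/\mathbf\Theta_{\rm bad}$. By Theorem 7.1, these embed in $\mathbb V(C_0)^{H/H^\circ}$, which has finite dimension. Proposition 4.1 now shows that
$$L^2(\sigma,\nu)^{K_S}\ \text{ is a subquotient of }\ \mathbb V(C_0)^{H/H^\circ}.\tag{8.1}$$

Hence $C_0$ is not empty. Choose $y\in C_0$. By Section 7.1 we have $\nu=h/2$, and the triple through $y$ defines an Arthur parameter $\psi$. Its centralizer is $A_\psi=Z_H(y)$, which is finite. This proves (1).

**Step 2: the Thom–Sebastiani decomposition.** Since $C_0=H/A_\psi$ is open, the right side of (8.1) is the space of $A_\psi$-invariants in the vanishing cohomology of $Q(y,\cdot)$ on $X'$. By Lemma 6.1 and Section 7.1, this function has only one critical point, the origin. The Thom–Sebastiani theorem [Mas01] gives
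$$\mathbb V(C_0)^{H/H^\circ}=\Big(\phi_{Q}(\omega_E)_0\otimes\bigotimes_{v\in S}\phi_y(\mathcal S_v|_{\Sigma_v})_0\Big)^{A_\psi}.$$

The quadratic form on $E$ is nondegenerate. Its Milnor fibre is homotopy equivalent to a sphere, so the first factor is the character $\det E$. By (K1), the multiplicity of $\pi^{K_S}$ as a composition factor of this module is
$$\dim\Big(\det E\otimes\bigotimes_v\tau_\psi(\pi_v)\Big)^{A_\psi}.\tag{8.2}$$
This number must be positive, which proves (2).

**Step 3: the sign character.** It remains to show that $\det E=\varepsilon_\psi$. Write
$$\widehat{\mathfrak g}=\bigoplus_{r,n}\lambda_{r,n}\otimes r\otimes\operatorname{Sym}^{n-1}$$
under $A_\psi\times W_k\times\mathrm{SL}_2$. Arthur's character is the product of the $\det\lambda_{r,n}$ over the symplectic $r$ with root number $-1$. Only even $n$ contribute, since $\lambda_{r,n}$ is symplectic for such $r$ when $n$ is odd.

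As $\nu=h/2$, only $s=\frac12$ occurs in the definition of $E$. Thus
$$E=\bigoplus_r\ \bigoplus_{n\text{ even}}\lambda_{r,n}\otimes Z(r,\tfrac12).$$
If $r\not\cong r^\vee$, the terms for $r$ and $r^\vee$ are dual, and their determinants cancel. If $r$ is orthogonal and $n$ is even, then $\lambda_{r,n}$ is symplectic and has trivial determinant. If $r$ is symplectic, $\det\lambda_{r,n}$ is quadratic, and $\dim Z(r,\frac12)$ is odd exactly when the root number is $-1$.

So $\det E=\varepsilon_\psi$, and (8.2) equals $m_\psi(\pi)$. This proves (3). $\square$

## 9. Existence of residual representations

In this section we prove Theorem 1.2. In both parts $C_0$ is not empty and $E=0$, and the point is that $\kappa$ loses no information.

*Proof of Theorem 1.2(1).* Let $e^0_v\in\widehat{\mathcal H}_v$ be an idempotent projecting $\mathcal S_v$ onto a summand $\mathcal{IC}(\pi_v^0)$. Put $e^0=\bigotimes_ve_v^0$.

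The sheaf $\mathcal{IC}(\pi_v^0)$ is the intersection complex of the orbit of $x_v$, with trivial local system. Its restriction to $\Sigma_v$ is a skyscraper at the origin. Hence
$$e^0\Phi=\omega_Y,\qquad e^0\mathbb V(Y)=\mathcal O^{W_H}.$$
This module is torsion-free, and the groups $Z_{\widehat M}(\varphi_v)$ act trivially on its localization.

If $\nu$ is dominant for $P$, then $Y_P=Y$. Since $\partial_H:\mathcal O\to\mathcal O^{W_H}$ is surjective, we get $e^0\mathbf\Theta=e^0\mathbb V(Y)$.

In cases (a) and (b) we have $W_\sigma=N_H(D)/Z_H(D)$. So $\kappa$ is injective on the $H/H^\circ$-invariants of $e^0\mathbf\Theta$. By Theorem 7.1,
$$e^0(\Theta/\Theta_{\rm bad})=e^0\mathbb V(C_0)^{H/H^\circ}=\mathbb C.$$
By Proposition 4.1, the dimension of this space is the multiplicity of $\bigotimes_v\pi_v^0$. $\square$

*Proof of Theorem 1.2(2).* Here $J=\widehat G$, the group $H$ is connected, and $W_\sigma=W_H$. The eigenvalues of $\nu$ are integers, because distinguished nilpotent elements are even.

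Take $S=\{v,v'\}$. Both Vogan varieties and both slices are equal to $V=\widehat{\mathfrak g}_1=Y^*$. Both carry the same complex $\mathcal S$, and $Q=\langle y,z+z'\rangle$.

Dimensional reduction [Dav17, Theorem A.1] identifies $\mathbb V(Y)$ with the cohomology of $\mathcal S\boxtimes\mathcal S$ supported on $\{z+z'=0\}$. As $\mathcal S$ is self-dual and invariant under scaling, we obtain
$$\mathbb V(Y)=\operatorname{Ext}^*_H(\mathcal S,\mathcal S).$$
By (K1) this is free over $\mathcal O^{W_H}$. Therefore $\kappa$ is injective.

Put $V_P=V\cap\widehat{\mathfrak n}_P^-$. Let $\mathcal S_P$ be the summand of $\mathcal S$ obtained by push-forward from $H\times^BV_P$, where $B$ is the Borel subgroup of $H$ determined by $\mathfrak c_P$. Then
$$\mathbb I_P=\operatorname{Ext}^*(\mathcal S_P,\mathcal S)\otimes_{\mathcal O}\operatorname{Ext}^*(\mathcal S,\mathcal S_P).$$

We claim that $\theta_P$ is composition, up to sign. Each of the two maps is $\partial_H$ applied to an $\mathcal H\otimes\mathcal O$-linear map $\mathbb I_P\to\mathrm H_D^*(X,\Phi)$. By absolute simplicity, these two linear maps are proportional. On the constant summand, both take the generator to $\pm\,\mathrm{eu}(V/V_P)$ times the generator. This proves the claim.

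The identity of $\mathcal S$ is a sum of projections onto summands $\mathcal S_P$. Hence $\mathbf\Theta=\mathbb V(Y)$. Theorem 7.1 and Proposition 4.1 now give
$$L^2(\sigma,\nu)^{K_S}\cong\mathbb V(C_0).$$
By Section 8.2, the multiplicity of $\pi$ is $m_\psi(\pi)$.

Finally, let $\pi_v$ be an Iwahori-spherical member of $\Pi^{\rm ABV}_{\psi_v}$. Let $\pi_{v'}$ correspond to the Verdier dual of $\mathcal{IC}(\pi_v)$, and take the spherical representation at every other place. Then $\tau_\psi(\pi_{v'})$ is dual to $\tau_\psi(\pi_v)$, so $m_\psi(\pi)>0$. Thus $\pi_v$ is a local component of $L^2(\sigma,\nu)$. The converse is Theorem 1.1(2). $\square$
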